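# Rotating vortex caps and patches: from the bifurcation point to right-angle corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** García, Hassainia and Roulley proved that small-amplitude rotating vortex caps bifurcate from zonal caps with one or two interfaces on the sphere. We construct global branches. With one interface, for every latitude and every symmetry $m\ge2$, the branch continues until the fluid stagnates on the interface. For large $m$ we allow any number of non-resonant interfaces, and we prove that the branch ends in caps with right-angle corners, under a condition on the shear. The condition holds for small polar caps, for nearly hemispherical caps, and at every interface that is not the core of a jet. The same estimates prove, for all large $m$, the conjecture of Hassainia, Masmoudi and Wheeler that patches with $90^\circ$ corners arise as limits along the planar Burbea branch.

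## 1. Introduction

### Setting

Let $z=\cos\theta$ be the height and $\varphi$ the longitude on $\mathbb S^2$. For $D\subset\mathbb S^2$ let $-\Delta\psi_D=\mathbf 1_D-|D|/4\pi$.

A *vortex cap* with $L$ interfaces consists of Jordan domains $D_1\Subset\dots\Subset D_L$ containing the north pole, together with jumps $J_i\ne0$. Its stream function is $\psi=\sum J_i\psi_{D_i}$ and its absolute vorticity is $\omega=-\Delta\psi$. It is a solution of the Euler equations rotating with angular velocity $\Omega$ if
$$U=\psi-\Omega z\quad\text{is constant on each }\partial D_i .$$
We call $|\nabla U|$ the *relative speed*. A rotation of the sphere itself only adds a constant to $\Omega$, so we work in the inertial frame.

A zonal cap has $D_i=\{z>z_i\}$. Its fluid angular velocity is
$$V(z)=\frac{d\psi}{dz}=\sum_i\frac{J_i}2\min\Big(\frac{1+z_i}{1+z},\frac{1-z_i}{1-z}\Big).$$

### Previous results

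On the sphere, García, Hassainia and Roulley [GHR] constructed local curves of $m$-fold $C^{1,\alpha}$ caps near zonal ones. They treat $L=1$ for all $m$, and $L=2$ for large $m$, and they let one vorticity value vary along the curve. They leave $L\ge3$ open. I know of no global continuation of rotating caps, and no construction of caps whose interface is a Jordan curve with corners.

In the plane, the local branches from the disc are due to Burbea [B]; see also [HMV]. Hassainia, Masmoudi and Wheeler [HMW] extended them to global curves, along which the minimum over the boundary of the *angular component* of the relative velocity tends to zero. That conclusion allows overturning without stagnation. Following the computations in [WOZ, O], they conjectured that patches with $90^\circ$ corners arise as limits along these curves.

Wang, Zhang and Zhou [WZZ] showed that singular points of Lipschitz rotating patches are right-angle corners. Huang, Tong and Zheng [HTZ] constructed patches with such corners for $m\ge12$, by a fixed-point argument that does not connect them to the disc. The conjecture is recorded as open in [HTZ] and [QZ].

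### New results

Fix a zonal cap. An *$m$-fold branch* is a connected set $\mathcal C$ of pairs (cap, $\Omega$), in the topology of uniform convergence of parametrized interfaces. One element is the zonal cap. All the others are non-zonal rotating caps that

- have the same jumps and areas as the zonal cap, hence the same vorticity values;
- are invariant under $\varphi\mapsto-\varphi$ and $\varphi\mapsto\varphi+2\pi/m$;
- have real-analytic interfaces on which the relative speed is positive.

**Theorem 1.** Let $L=1$, $J_1=1$, $z_1\in(-1,1)$ and $m\ge2$. An $m$-fold branch $\mathcal C$ bifurcates at $\Omega=\frac{m-1}{2m}$ and satisfies
$$\inf_{\mathcal C}\ \min_{\partial D_1}|\nabla U|=0 .$$
More precisely, either the interfaces come arbitrarily close to a pole, or $\overline{\mathcal C}$ is compact and contains a non-zonal solution with a stagnation point on its (possibly self-touching) interface.

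We say that $\mathcal C$ *ends in corners* on the $k$-th interface if $\overline{\mathcal C}$ is compact, $\overline{\mathcal C}\setminus\mathcal C$ is nonempty, and every element of $\overline{\mathcal C}\setminus\mathcal C$ is a rotating cap of the following kind. Its interfaces are analytic except at $m$ or $2m$ points of $\partial D_k$, and at each of these points two $C^1$ arcs meet at a right angle.

After rescaling, and possibly reversing, time we may assume $J_k=1$. Define the shear parameter
$$\beta=(1-z_k^2)V'(z_k-)=1+(1-z_k^2)V'(z_k+).$$

**Theorem 2.** There is a universal $\delta>0$ with the following property. Let $L\ge1$, $J_k=1$, and $V(z_i)\neq V(z_k)$ for all $i\ne k$. There is $m_0$, universal if $L=1$, such that for each $m\ge m_0$ an $m$-fold branch $\mathcal C$ bifurcates at $\Omega=V(z_k)-\frac1{2m}+O(e^{-cm})$, and the following hold.

1. Either $\mathcal C$ ends in corners on the $k$-th interface, or it contains a cap whose $k$-th interface is tangent to a meridian.
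2. Suppose that
$$\beta\le\delta,\qquad\text{or}\qquad|\beta-\tfrac12|\le\delta,\qquad\text{or}\qquad\beta\ge1-\delta. \tag{1.1}$$
Then $\mathcal C$ ends in corners, and all interfaces in $\overline{\mathcal C}$ are Lipschitz graphs over the longitude. In the first and third cases there are exactly $m$ corners.
3. If $L=1$ and $z_1=0$, then $\overline{\mathcal C}$ contains a cap with exactly $2m$ corners.

For $L=1$ we have $\beta=(1+z_1)/2$, so (1.1) covers interfaces near a pole or near the equator. In general (1.1) holds whenever $V'(z_k-)V'(z_k+)\ge0$, that is, when the interface is not the core of a jet. For $L=2$, the hypothesis $V(z_1)\ne V(z_2)$ is the generic non-degeneracy condition of [GHR].

**Theorem 3.** There is a universal $m_0$ such that the following holds for $m\ge m_0$. Let $(D(t),\Omega(t))_{t\ge0}$ be the global curve of $m$-fold planar patches of [HMW]. Every sequence $t_j\to\infty$ has a subsequence along which $\Omega(t_j)$ converges and the polar graphs $\partial D(t_j)$ converge uniformly. The limit is a rotating patch whose boundary is analytic except at exactly $m$ right-angle corners.

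The constants $\delta$ and $m_0$ are not computed, and uniqueness of the limits is not claimed. When (1.1) fails, I do not exclude the second alternative in Theorem 2(1).

The main step is Proposition 6, which bounds the height of the interface and prevents overturning. Its part (b) is a quantitative form of the monotonicity of "stream function divided by depth" used in [HTZ].

## 2. Coordinates and kernel estimates

Put $x=m\varphi\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and $y=m\log\tan(\theta/2)$. The metric becomes $\rho_m(y)(dx^2+dy^2)$, where
$$\rho_m=m^{-2}(1-z^2),\qquad dz/dy=-m\rho_m,\qquad|\rho_m'|\le2\rho_m/m. \tag{2.1}$$
These coordinates preserve angles. From now on $\nabla$ and $\Delta$ refer to $(x,y)$, and a bar over a function of $(x,y)$ denotes its mean in $x$. The zero-mean part of the Green function of the cylinder is
$$\widetilde G(x,y)=\sum_{n\ge1}\frac{e^{-n|y|}\cos nx}{2\pi n},\qquad|\widetilde G|\le Ce^{-|y|}\big(1+\big|\log|\sin\tfrac x2|\big|\big). \tag{2.2}$$

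A *profile* is a continuous function $g:I=[y_B,y_A]\to[0,\pi]$ with $g(y_B)=\pi$ and $g(y_A)=0$. Its *height* is $h=y_A-y_B$. We set
$$D=\{y<y_B\}\cup\{y\in I,\ |x|<g(y)\},\qquad\Gamma=\{(g(y),y):y\in I\},\qquad\Sigma=\mathbb T\times I .$$
The arc $\Gamma$ joins the crest $A=(0,y_A)$ to the trough $B=(\pi,y_B)$. Let
$$\mu=\int_I\sin g>0,\qquad\sigma(y)=\int_Ie^{-|y-y'|}\sin g(y')\,dy' .$$
Then $\sigma\le2$, and $e^{-h}\mu\le\sigma\le\mu$ on $I$.

For a weight $\rho$ on $I$, the decaying solution of $-\Delta\Phi=\rho\,(\mathbf 1_D-g/\pi)\mathbf 1_\Sigma$ is
$$\Phi(x,y)=\frac1\pi\sum_{n\ge1}\frac{\cos nx}{n^2}\int_Ie^{-n|y-y'|}\sin(ng(y'))\,\rho(y')\,dy'. \tag{2.3}$$
Hence
$$-\Phi_x=\int_IG(x,g(y'),y-y')\rho(y')\,dy',\qquad G(x,\xi,t)=\frac1{4\pi}\log\frac{\cosh t-\cos(x+\xi)}{\cosh t-\cos(x-\xi)}. \tag{2.4}$$
Here $G$ is the Dirichlet Green function of $(0,\pi)\times\mathbb R$. The inequality $\log(a/b)\ge(a-b)/a$ gives
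$$G(x,\xi,t)\ge\frac{\sin x\sin\xi}{2\pi(\cosh t-\cos(x+\xi))}\ge\frac{e^{-|t|}}{4\pi}\sin x\sin\xi. \tag{2.5}$$

**Lemma 4.** With constants depending only on positive upper and lower bounds for $\rho$,
$$-\Phi_x\ge c\,\sigma(y)\sin x\ \ (0\le x\le\pi),\qquad|\Phi|+|\nabla\Phi|\le C\sqrt{\sigma(y)},\qquad\|\nabla\Phi\|_{C^{1/2}}\le C .$$

*Proof.* The first bound follows from (2.5). Since $|\sin ng|\le\min(1,n\sin g)$, the $n$-th term of (2.3) and its gradient are at most $C\min(n^{-2},\sigma)$. Its second derivatives are at most $C/n$. Summation gives the other two bounds. ∎

**Lemma 5.** Suppose $u\in C^1(\Sigma)$ vanishes on $\Gamma$, and $-u_x\ge c_0\mu\sin x$ for $0\le x\le\pi$, with $c_0>0$. Then $g'=-u_y/u_x$ wherever $0<g<\pi$, and $\max_\Gamma|u_y|\ge c_0$.

*Proof.* The first claim is the implicit function theorem. Therefore
$$\mu\max_\Gamma|u_y|\ge\int_{\{0<g<\pi\}}|u_x||g'|\sin g\,dy\ge c_0\mu\int_0^\pi\sin^2x\,dx.\qquad∎$$

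## 3. A priori estimates for monotone interfaces

Let $\beta\in\mathbb R$ and $0<\varepsilon\le\frac12$. An *$\varepsilon$-wave* consists of a strictly decreasing profile $g$ and a function
$$u=\bar u(y)+\Phi+\zeta\ \text{ on }\Sigma,\qquad\bar u''=\rho\,(b-g/\pi),\qquad u=0\text{ on }\Gamma,$$
subject to two conditions:

- $\rho$ and $b$ are smooth on $I$, and $|\rho-1|,\ |\rho'|,\ |b-\beta|\le\varepsilon$.
- $\zeta\in C^2(\Sigma)$ is even and has mean zero in $x$, and its derivatives of order at most $2$ are bounded by $\varepsilon\mu$.

Thus $\Delta(u-\zeta)=\rho(b-\mathbf 1_D)$. Since $|\zeta_x|\le2\varepsilon\mu\sin x$ on $[0,\pi]$, Lemma 4 gives
$$-u_x\ge c\,\sigma(y)\sin x\qquad(0\le x\le\pi) \tag{3.1}$$
with an absolute constant $c$, provided $\varepsilon e^h$ is small. In that case $u_y\le0$ on $\Gamma$, by Lemma 5.

The class of $\varepsilon$-waves is preserved by the reflection
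$$(x,y,u,g,b,\beta)\mapsto(\pi-x,\,-y,\,-u,\,\pi-g,\,1-b,\,1-\beta), \tag{3.2}$$
which exchanges crest and trough.

**Proposition 6.** There are universal $H,\delta,c>0$ and $\varepsilon_0\in(0,\delta)$ such that every $\varepsilon_0$-wave with $h\le H$ has the following properties.

- **(a)** $h<H$.
- **(b)** If $\beta\ge1-\delta$, then $-u_y\ge c(y_A-y)$ on $\Gamma$. If $\beta\le\delta$, then $-u_y\ge c(y-y_B)$ on $\Gamma$.
- **(c)** If $|\beta-\frac12|\le\delta$, then $-u_y\ge c\min(y_A-y,\,y-y_B)$ on $\Gamma$.

### Proof of (a)

It suffices to find a large integer $H$ such that no $e^{-2H}$-wave has height $H$. Suppose instead that for every large $j$ there is an $e^{-2j}$-wave with $I=[0,j]$. Constants in this proof are absolute, and limits are taken as $j\to\infty$.

Since $u=0$ on $\Gamma$,
$$\bar u(y)=-(\Phi+\zeta)(g(y),y). \tag{3.3}$$
So $|\bar u|\le C$ on $I$. This forces $|\beta|\le3$, since otherwise $|\bar u''|\ge\frac12$ throughout $I$. Hence $\bar u''=\beta-g/\pi+O(e^{-2j})$, where $\beta-g/\pi$ is increasing.

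Let $d=\min(y,j-y)$. Second differences of $\bar u$ over $[y,y+d]$ and $[y-d,y]$ give
$$|g(y)-\pi\beta|\le C/d^2. \tag{3.4}$$
Along a subsequence, $\beta\to\beta_\infty\in[0,1]$. By (3.4), both $g(j/3+\cdot)$ and $g(2j/3+\cdot)$ tend locally uniformly to $\pi\beta_\infty$. Dominated convergence in (2.3) and (3.3) then gives $\bar u(2j/3)-\bar u(j/3)\to0$.

A function with increasing second derivative has nonnegative third differences. Therefore
$$\bar u(j)-3\bar u(2j/3)+3\bar u(j/3)-\bar u(0)\ge-o(1),$$
and so $\bar u(0)-\bar u(j)\le o(1)$. On the other hand, (3.1) and $u(A)=u(B)=0$ give $\bar u(0)\ge c\sigma(0)$ and $\bar u(j)\le-c\sigma(j)$. Thus $\sigma(0)+\sigma(j)\to0$.

It follows that $\int_{\{d\le R\}}\sin g\to0$ for each fixed $R$. By (3.4), $\sin\pi\beta_\infty=0$. Using (3.4) again,
$$\sup_I\sigma\le e^R\big(\sigma(0)+\sigma(j)\big)+C/R^2+o(1)$$
for every $R$, so $\sup_I\sigma\to0$. Lemma 4 and (3.3) show that $\nabla\Phi\to0$ and $\bar u\to0$ uniformly on $\Sigma$. Since $\bar u''$ is bounded, $\bar u'\to0$ too. Hence $\sup_\Sigma|u_y|\to0$.

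Let $I'=\{\pi/4\le g\le3\pi/4\}$. On this interval $\sigma\ge c\min(|I'|,1)$, so $|I'|\to0$. By Lemma 5 and (3.1),
$$|I'|\sup_\Sigma|u_y|\ge\int_{I'}|u_x||g'|\,dy\ge c|I'| .$$
This is a contradiction. ∎

### Notation for (b) and (c)

Now $H$ is fixed, constants may depend on it, and $\varepsilon$ is small. By continuity it suffices to treat points $p=(x_0,y_A-\ell)\in\Gamma\setminus\{A,B\}$. We regard $g,\rho,b$ as functions of the depth $y_A-y$, denoted by $t$ or $s$. Put
$$\Lambda f=f(A)-f(p)-\ell f_y(p).$$
Then, by Taylor's formula and the evenness of $\zeta$,
$$\Lambda u=-\ell u_y(p),\qquad|\Lambda\zeta|\le\varepsilon\mu x_0^2+\varepsilon H\ell^2. \tag{3.5}$$

### Proof of (b)

By (3.2) we may assume $\beta\ge1-\delta$. Let $E=\Sigma\setminus D$, extended periodically in $x$.

Define $\bar N(t)$ by $\bar N(0)=0$, $\bar N''=-\rho(1-g/\pi)$ on $[0,h]$, and $\bar N'=0$ for $t\ge h$. The function $N=\Phi(A)-\Phi+\bar N$ is bounded on the half-plane $t>0$, and
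$$-\Delta N=\rho\mathbf 1_E,\qquad N(x,0)\ge c\mu(1-\cos x).$$
On $\Sigma$ we have $u-\zeta=Z(t)-N$ with $Z''=\rho(b-1)$. Hence
$$\Lambda(u-\zeta)=\int_0^\ell t\rho(b-1)\,dt+(N-tN_t)(p).$$
We represent $N$ by the Poisson and Green kernels of the half-plane and write $\xi=x-x_0$.

The Poisson integral contributes to $(N-tN_t)(p)$ the amount
$$\int_{\mathbb R}\frac{2\ell^3N(x_0+\xi,0)}{\pi(\xi^2+\ell^2)^2}\,d\xi\ge c\mu\big(1-(1+\ell)e^{-\ell}\cos x_0\big)\ge c'\mu x_0^2 .$$
This absorbs the term $\varepsilon\mu x_0^2$ in (3.5).

The Green kernel is $G_0=\frac1{2\pi}\operatorname{artanh}(1/\chi)$, where $\chi=(\xi^2+t^2+s^2)/(2ts)$. Set
$$Q=\frac{ts}{2\pi}\Big(\chi\operatorname{artanh}\frac1\chi-1\Big)\ge\frac{ts}{6\pi\chi^2}.$$
For $\xi\neq0$, differentiation gives $\partial_sQ=s(G_0-t\,\partial_tG_0)$, and $Q=O(s^3)$ as $s\to0$. Because $g$ is monotone, each vertical section of $E$ is an interval $0<s<T$. Integrating by parts,
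$$\int_0^T(G_0-t\,\partial_tG_0)\rho\,ds=\frac{\rho Q}{s}\Big|_{s=T}+\int_0^T\frac{\rho-s\rho_s}{s^2}\,Q\,ds\ge\frac14\int_0^T\frac Q{s^2}\,ds .$$
Altogether,
$$-\ell u_y(p)\ge\int_0^\ell t\rho(b-1)\,dt-\varepsilon H\ell^2+c\iint_E\frac{\ell^3s\,dx\,ds}{(\xi^2+\ell^2+s^2)^2}. \tag{3.6}$$

Let $\nu=\int_I(\pi-g)\ge\mu$. By Lemma 5, $\max_\Gamma(-u_y)\ge c_1>0$. By Lemma 4 and the equation for $\bar u$,
$$\operatorname{osc}_\Sigma u_y\le C\big(\sqrt\nu+|\beta-1|+\varepsilon\big).$$
So there are $\nu_0,\delta_0>0$ such that $-u_y\ge c_1/2$ on $\Sigma$ whenever $\nu\le\nu_0$ and $|\beta-1|\le\delta_0$. If $\beta\ge1+\delta_0$, the first term of (3.6) proves the claim.

Taking $\delta\le\delta_0$, we are left with the case $\nu>\nu_0$. We show that the last term of (3.6) is then at least $c_2\ell^2$, with $c_2$ independent of $\delta$ and $\varepsilon$.

- If $\ell\ge\nu_0/2\pi$, this follows from $\iint_{E\cap\{0<x<\pi\}}s\ge\nu^2/2\pi$.
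- Otherwise, $\nu\le\pi\ell+H(\pi-x_0)$ gives $\pi-x_0\ge\ell/H$. Then $E$ contains the rectangle $(x_0,x_0+\ell/H)\times(0,\ell)$, and the bound follows by scaling.

For small $\delta$ and $\varepsilon$, (3.6) now gives $-u_y(p)\ge c_2\ell/2$. ∎

### Proof of (c)

By (3.2) it suffices to prove $-u_y(p)\ge c\ell$ when $x_0\le\pi/2$.

Let $v=-\Phi_x$. The open vertical segment from $p$ to $(x_0,y_A)$ lies outside $\overline D$, so $(u-\zeta)_{yy}=\rho b+v_x$ on it. Taylor's formula gives
$$\Lambda(u-\zeta)=\int_0^{x_0}v(x,y_A)\,dx+\int_0^\ell t\,\big(\rho b+v_x(x_0,y_A-t)\big)\,dt .$$
A quarter of the first integral is at least $c\mu x_0^2$, which absorbs the term $\varepsilon\mu x_0^2$ in (3.5). Inserting (2.4) in the rest, we obtain
$$-\ell u_y(p)\ge\int_0^\ell t\rho b\,dt-\varepsilon H\ell^2+\int_0^hF(g(s),s)\rho(s)\,ds, \tag{3.7}$$
where
$$F(\xi,s)=\tfrac34S(\xi,s)+\int_0^\ell t\,(P_{x_0+\xi}-P_{x_0-\xi})(s-t)\,dt,$$
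$$S(\xi,s)=\int_0^{x_0}G(x,\xi,s)\,dx,\qquad P_a(t)=\frac{\sin a}{4\pi(\cosh t-\cos a)} .$$
Fubini's theorem applies because $\|P_a\|_{L^1(\mathbb R)}\le\frac12$.

*For $x_0<\xi<\pi$ we have $F\ge0$.* Indeed, $P_{x_0+\xi}(t)-P_{x_0-\xi}(t)$ has the sign of $\sin\xi\,(\cosh t\cos x_0-\cos\xi)$. This is positive because $\cos x_0\ge0$.

*For $0<\xi<x_0$ we claim that*
$$F(\xi,s)+(\tfrac12-\kappa)s_+\ge0 \tag{3.8}$$
*for a universal $\kappa\in(0,\frac12)$.*

In the strip $(0,x_0)\times\mathbb R$ the left side is bounded below. Since $P_a(t)$ is harmonic in $(a,t)$, its Laplacian is $(-\frac34+\frac12-\kappa)$ times length measure on $\{s=0\}$. So it is superharmonic. It is nonnegative on $\xi=0$. As $\xi\uparrow x_0$, the kernel $2P_{x_0-\xi}$ is an approximate identity, while $P_{2x_0}\ge0$. By the Phragmén–Lindelöf principle, (3.8) therefore follows from
$$\tfrac34S(x_0,s)+\int_0^\ell t\,P_{2x_0}(s-t)\,dt\ge\kappa s\qquad(0\le s\le\ell). \tag{3.9}$$

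By (2.5), $S(x_0,s)\ge cx_0^3/(s^2+x_0^2)$. This proves (3.9) if $s\le x_0$ or $x_0\ge\pi/4$. Otherwise $P_{2x_0}\ge c/x_0$ on $[0,x_0/2]$, and the range $s-x_0/2\le t\le s$ contributes at least $cs$ to the integral. This proves the claim.

We have $g(s)<x_0$ for $s<\ell$ and $g(s)>x_0$ for $s>\ell$. So (3.7) gives
$$-\ell u_y(p)\ge\int_0^\ell t\rho\,(b-\tfrac12+\kappa)\,dt-\varepsilon H\ell^2\ge c\ell^2$$
when $\delta$ and $\varepsilon$ are small compared with $\kappa$. ∎

## 4. Regular points and stagnation points

Near each interface, a multiple $u$ of $U-\text{const}$ satisfies
$$\Delta u=\rho\,(b-\mathbf 1_D),\qquad u=0\text{ on }\partial D, \tag{4.1}$$
with $\rho>0$ and $b$ analytic. In particular $u\in C^{1,\alpha}$.

*The interface is analytic wherever $\nabla u\ne0$.* It is $C^{1,\alpha}$ there by the implicit function theorem. Up to $C^{1,\alpha}$ terms, the first derivatives of $u$ are single-layer potentials with Hölder densities, so $u$ is $C^2$ up to the interface from each side. We then apply, as in [HMW], a theorem of Kinderlehrer, Nirenberg and Spruck [KNS, §3]. It states that a $C^1$ curve is analytic if a $C^1$ function vanishes on it with nonzero gradient, is $C^2$ up to it from both sides, and solves an analytic elliptic equation on each side.

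The next lemma treats stagnation points without assuming a Lipschitz boundary. The logarithmic expansion in its proof is familiar from [O, ASW].

**Lemma 7.** Let $g$ be a nonincreasing profile with $A=(0,0)$. Near $A$, let $u$ be even in $x$, vanish on $\Gamma$ and satisfy (4.1). Suppose that $\nabla u(A)=0$, $b(A)\ge0$, and $u(x,0)\le-cx^2$ with $c>0$. Then $g$ is $C^1$ near $0$, up to the endpoint, and $g'(0-)=-1$. Thus $D$ has a right-angle corner at $A$.

*Proof.* Write $q=x+iy$ and $r=|q|$. By monotonicity, $\Gamma$ meets each small circle $|q|=r$ exactly once, at an angle $\alpha(r)\in[0,\pi/2]$ from the downward vertical.

Up to a holomorphic function, $u_x-iu_y=\frac1{2\pi}\int_{|q'|<r_0}\frac{\Delta u(q')}{q-q'}$. Subtract the value at $q=0$. The region $|q'|<2r$ contributes $O(r)$. Elsewhere
$$\frac1{q-q'}+\frac1{q'}=-\frac q{q'^2}+O\Big(\frac{r^2}{|q'|^3}\Big).$$
Since $q'^{-2}$ has mean zero on circles, we obtain the first formula below. The second follows by integration along rays:
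$$\nabla u=2\tau(r)(-x,y)+O(r),\qquad u=\tau(r)(y^2-x^2)+O(r^2), \tag{4.2}$$
where
$$\tau(r)=\frac{\rho(A)}{4\pi}\int_r^{r_0}\sin2\alpha(s)\,\frac{ds}s .$$
The integrand is nonnegative.

Suppose that $\tau$ stays bounded. Along a sequence $r\to0$, the functions $u(r\,\cdot)/r^2$ converge in $C^1_{\rm loc}$ to some $u_0$ with $|u_0|\le C|q|^2$ and $u_0(x,0)\le-cx^2$. The curves $\Gamma/r$ are $1$-Lipschitz graphs in axes rotated by $\pi/4$. So a subsequence converges to a monotone curve, on which $u_0=0$. Its angle function $\alpha_0$ is continuous, and the convergence of $\tau$ forces $\sin2\alpha_0\equiv0$. There are two cases.

- If $\alpha_0\equiv\pi/2$, then $u_0(x,0)=0$.
- If $\alpha_0\equiv0$, then $\Delta u_0=\rho(A)b(A)$. By Liouville's theorem $u_0$ is a quadratic form. It is even in $x$ and vanishes on the negative $y$-axis, so $u_0=\frac12\rho(A)b(A)x^2\ge0$.

Both contradict $u_0(x,0)\le-cx^2$. Hence $\tau(r)\to\infty$.

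On $\Gamma$, (4.2) gives $\tau\cos2\alpha=O(1)$. So $\alpha\to\pi/4$, and $\nabla u/(2\tau r)\to-(1,1)/\sqrt2$ along $\Gamma$. Therefore $g'=-u_y/u_x\to-1$. ∎

By (3.2), the corresponding statement holds at $B$ when $b(B)\le1$.

## 5. The global branch

### Parametrization

Fix a zonal cap and $k$ with $J_k=1$. Let $y_i$ be the value of $y$ at $z=z_i$, and put $\rho_*=\rho_m(y_k)$ and $\rho=\rho_m/\rho_*$. Let
$$K=\{\gamma\in C([0,1];[0,\pi]):\gamma(0)=\pi,\ \gamma(1)=0\},\qquad\hat\mu=\int_0^1\sin\gamma>0 .$$
The set $K$ is closed and convex. For $(\gamma,\lambda)\in K\times[0,\infty)$ put
$$z(s)=z_k-m\rho_*\lambda\Big(s-\frac1\pi\int_0^1\gamma\Big),\qquad0\le s\le1 .$$
We work on the relatively open set $\mathcal U$ where $|z(s)|<1$ for all $s$. If $L\ge2$, we also require $h<2H$, assume the hypotheses of Theorem 2, and take $m$ large.

Let $y(s)$ correspond to $z(s)$. For $\lambda>0$, the profile $g(y(s))=\gamma(s)$ defines a set $D_k=D$ with the same area as $\{z>z_k\}$. Moreover $y_k\in I$ and $\rho\,dy=\lambda\,ds$. The value $\lambda=0$ corresponds to the zonal cap, with $h=0$.

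For $i\ne k$ let
$$D_i=\{z>z_i-\lambda f_i(x)/m\},$$
where $f_i$ is continuous and even, has mean zero, and satisfies $\|f_i\|_\infty\le1$. These sets also have the zonal areas. We call $\{|z-z_i|\le\lambda/m\}$ the $i$-th band, and $\Sigma$ the $k$-th band.

Estimates below are made on sets $\{h\le H'\}$. Their constants depend on $H'$ and, if $L\ge2$, on the zonal cap. They do not depend on $m$. Distinct bands are at distance at least $cm$ in $y$.

The zero-mean part of $\psi$ is $\rho_*(\Phi+\zeta)$, where
$$\frac{\zeta(x,y)}\lambda=\sum_{i\ne k}\frac{J_i}{m^2\rho_*}\int_{\mathbb T}\int_0^{f_i(x')}\widetilde G\big(x-x',\,y-y_i(\lambda t)\big)\,dt\,dx' \tag{5.1}$$
and $y_i(\tau)$ is the level $z=z_i-\tau/m$. If $L=1$, then $\zeta=0$.

The mean satisfies $-((1-z^2)\bar\psi_z)_z=\bar\omega$. This gives
$$|\bar\psi_z|\le\sum|J_i|,\qquad|\partial_y\bar\psi_z|\le\frac3m\sum|J_i|,$$
and the same bounds hold for $V$. Since the areas are the zonal ones, $\bar\psi_z=V$ outside the bands. Hence $\bar\psi_z=V(z_i)+O(1/m)$ on the $i$-th band.

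Choose $\Omega$ so that $U(A)=U(B)$. Set $u=(U-U(B))/\rho_*$ and $w(x,s)=u(x,y(s))/\lambda$. Explicitly,
$$w(x,s)=m\int_0^s\big(\Omega-\bar\psi_z(z(s'))\big)\,ds'+W(x,s)-W(\pi,0),$$
$$W(x,s)=\frac1\pi\sum_{n\ge1}\frac{\cos nx}{n^2}\int_0^1e^{-n|y(s)-y(s')|}\sin n\gamma(s')\,ds'+\frac{\zeta(x,y(s))}\lambda,$$
and $\Omega$ is determined by $w(0,1)=0$.

These formulas also make sense at $\lambda=0$. The series for $W$ and $W_s$ have terms $O(n^{-2})$, and $y\mapsto\widetilde G(\cdot,y)$ is uniformly continuous into $L^1(\mathbb T)$. So $\Omega$, $w$ and $w_s$ depend continuously on $(\gamma,\lambda,f)$ in the uniform norm, including at $\lambda=0$. Using $|W|\le C$, the identity $w_s=u_y/\rho$, and Lemma 4, we get
$$|\Omega-V(z_k)|\le C/m,\qquad\|w_s\|_{C^{1/2}}\le C. \tag{5.2}$$

### Solving for the other interfaces

**Lemma 8.** Let $L\ge2$. For large $m$ there is a continuous map $f=f(\gamma,\lambda)$ on $\mathcal U$ such that, for each $i\ne k$, $U$ is constant and $U_z\ne0$ on $\partial D_i$. Moreover
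$$\|\zeta\|_{C^2(\Sigma)}\le Ce^{-cm}\lambda\hat\mu. \tag{5.3}$$
At $\lambda=0$,
$$W=\sum_{n\ge1}\Big(\frac1{2n}+\epsilon_n\Big)\eta_n\cos nx,\qquad\eta_n=\frac2{\pi n}\int_0^1\sin n\gamma,\qquad|\epsilon_n|\le Ce^{-cm}. \tag{5.4}$$

*Proof.* By (5.2) and Lemma 4, $U_z=V(z_i)-V(z_k)+O(1/m)$ on the $i$-th band. Here we also use $|\nabla\zeta|\le C$, which holds because $\nabla\widetilde G$ is integrable.

Let $\mathcal F_i(f)$ be the zero-mean part of $(m/\lambda)\,U|_{\partial D_i}$, as a function of $x$. By (5.1) it extends continuously to $\lambda=0$. Write
$$\mathcal F_i(f)=\big(V(z_k)-V(z_i)\big)f_i+\mathcal E_i(f).$$
We claim that $\mathcal E$ has Lipschitz constant $O(1/m)$ on the unit ball. Change $f$ by $d$ in the uniform norm. There are four effects.

1. Moving the evaluation point contributes $O(d/m)$, by the estimate on $U_z$.
2. By (2.2) and (5.1), $\zeta/\lambda$ changes by $O(d)$. This contributes $O(m\rho_*d)=O(d/m)$.
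3. The function $\bar\psi_z$ changes only on the bands with $i\ne k$, and there by $O(\lambda d/m)$. These bands have width $2\lambda/m$ in $z$, so this contributes $O(d/m)$.
4. On $\Sigma$, $\zeta/\lambda$ changes by $O(e^{-cm}d)$. Hence so does $\Omega$.

This proves the claim. Also $\|\mathcal E(0)\|_\infty\le Ce^{-cm}\hat\mu$, by (2.3). The contraction principle gives a unique zero $f$ of $\mathcal F$ in the unit ball. It is continuous in $(\gamma,\lambda)$ and satisfies $\|f\|_\infty\le Ce^{-cm}\hat\mu$. Now (5.1) gives (5.3).

At $\lambda=0$, the cosine coefficients of $f$ satisfy
$$(\Omega-V(z_i))f_{i,n}+\frac1{2nm}\Big(\sum_{j\ne k}J_je^{-n|y_i-y_j|}f_{j,n}+m^2\rho_*e^{-n|y_i-y_k|}\eta_n\Big)=0 .$$
Hence $|f_{i,n}|\le Ce^{-cm}|\eta_n|$, and (5.4) follows. ∎

For $L=1$, (5.4) holds with $\epsilon_n=0$ for every $m\ge2$.

### The fixed-point map

By (2.5) and (5.3), and by continuity at $\lambda=0$,
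$$w(x_1,s)-w(x_2,s)\ge c\hat\mu\,(\cos x_1-\cos x_2)\qquad(0\le x_1\le x_2\le\pi). \tag{5.5}$$
Define
$$T(\gamma,\lambda)(s)=\big|\{x\in[0,\pi]:w(x,s)>0\}\big| .$$
By (5.5) and (5.2), $\cos T(\gamma,\lambda)$ is Lipschitz with constant $C/\hat\mu$, and it depends continuously on $(\gamma,\lambda)$. Since $w(\pi,0)=w(0,1)=0$, the map $T$ takes $\mathcal U$ into $K$. It is compact on each set $\{h\le H',\ \hat\mu\ge c\}$.

Let $\mathcal O\subset\mathcal U$ be the relatively open set where
$$w(0,s)>0\ \ (s<1),\qquad w(\pi,s)<0\ \ (s>0),\qquad w_s(0,1)<0,\qquad w_s(\pi,0)<0. \tag{5.6}$$
Let $\mathcal R$ be the set of $(\gamma,\lambda)\in\mathcal O$ with $T(\gamma,\lambda)=\gamma$.

At a point of $\mathcal R$ with $\lambda>0$ we have $0<\gamma<\pi$ on $(0,1)$. Also $u=0$ and $\nabla u\neq0$ on $\Gamma$. By Section 4, this point is a rotating cap with analytic interfaces.

**Lemma 9.** The only fixed point of $T(\cdot,0)$ is $\gamma_0(s)=\arccos(2s-1)$. It has index $1$ and lies in $\mathcal O$. At this point $w_s=m(\Omega-V(z_k))=-\frac12-\epsilon_1$.

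*Proof.* At $\lambda=0$ we have $w=W(x)-W(\pi)-\kappa_0s$, with $\kappa_0=W(0)-W(\pi)>0$. So a fixed point $\gamma$ is the inverse function of $\eta=(W-W(\pi))/\kappa_0$.

By Fubini's theorem, the cosine coefficients of $\eta$ are the numbers $\eta_n$ in (5.4). Hence
$$\kappa_0\eta_n=\Big(\frac1{2n}+\epsilon_n\Big)\eta_n .$$
Since $\eta_1=2\hat\mu/\pi>0$, we get $\kappa_0=\frac12+\epsilon_1$ and $\eta_n=0$ for $n\ge2$. Thus $\eta=(1+\cos x)/2$. Conversely, $\gamma_0$ is a fixed point and satisfies (5.6).

Now multiply the modes $n\ge2$ of $W$ by a parameter in $[0,1]$. This homotopy preserves (5.5) and the uniqueness argument. It ends at the constant map $\gamma_0$, which has index $1$. ∎

Let $\mathcal C$ be the connected component of $(\gamma_0,0)$ in $\mathcal R$. It is an $m$-fold branch, and it bifurcates at the value of $\Omega$ stated in Theorems 1 and 2.

**Lemma 10.** $\mathcal C$ is not compact.

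*Proof.* This is the Leray–Schauder continuation argument, as in [R]. The space $\mathcal R$ is locally compact. So a compact component would lie in a compact, relatively open set $\mathcal C'\subset\mathcal R$.

Choose a bounded open neighbourhood $\mathcal N$ of $\mathcal C'$ such that $\overline{\mathcal N}\subset\mathcal O$, $\overline{\mathcal N}\cap\mathcal R=\mathcal C'$, and $T$ is compact on $\overline{\mathcal N}$. By general homotopy invariance [A, §11], the fixed-point index of $T(\cdot,\lambda)$ on the slice $\mathcal N_\lambda\subset K$ does not depend on $\lambda$. It equals $1$ at $\lambda=0$ by Lemma 9. It equals $0$ for large $\lambda$, where the slice is empty. This is a contradiction. ∎

**Lemma 11.** Fix $H'$, with $H'<2H$ if $L\ge2$. The set of $(\gamma,\lambda)$ with $h\le H'$ and $w(\gamma(s),s)\equiv0$ is compact.

*Proof.* The set is closed and consists of fixed points. So it suffices to bound $\hat\mu$ from below, and by Lemma 9 we may assume $\lambda>0$.

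Lemma 5 gives $\max|w_s|\ge c$. The Hölder bound (5.2) then gives $\max|w|\ge c'$. On the other hand, $w$ vanishes somewhere on each line $s=\text{const}$. Hence
$$\max|w|\le2\max|W|\le C\sum_nn^{-2}\min(1,n\hat\mu)+C\hat\mu\le C\sqrt{\hat\mu}.\qquad∎$$

## 6. Proofs of the theorems

### Proof of Theorem 1

Suppose first that $h$ is unbounded on $\mathcal C$. Along a sequence, $A$ or $B$ tends to a pole. Since $y_1\in I$, the difference $z(B)-z(A)$ stays bounded below. So
$$\Omega=\frac{\psi(B)-\psi(A)}{z(B)-z(A)}$$
stays bounded. The relative velocity fields on $\mathbb S^2$ are therefore equicontinuous. They vanish at the poles because $m\ge2$. Hence the relative speed at $A$ or $B$ tends to zero.

Suppose now that $h$ is bounded. By Lemmas 10 and 11, $\overline{\mathcal C}$ is compact and contains a point outside $\mathcal C$. Components are relatively closed, so this point is not in $\mathcal O$. By Lemma 9 it has $\lambda>0$. It satisfies $u=0$ on $\Gamma$ and the non-strict form of (5.6), with equality somewhere.

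If $w_s(0,1)=0$ or $w_s(\pi,0)=0$, then $A$ or $B$ is a stagnation point, because $u_x=0$ on the lines $x=0$ and $x=\pi$.

If $w(0,s)=0$ for some $s<1$, then (5.5) gives $s>0$ and $\gamma(s)=0$. The function $w(0,\cdot)$ has an interior minimum at $s$. So $(0,y(s))\in\Gamma$ is a stagnation point. The line $x=\pi$ is treated in the same way.

By continuity, the infimum of the relative speed over the interfaces in $\mathcal C$ is zero. ∎

### Proof of Theorem 2

Let $\omega_-$ be the vorticity just south of the $k$-th interface. Near $\Sigma$, (4.1) holds with $b=2\Omega z-\omega_-$. The zonal equation gives $\beta=2z_kV(z_k)-\omega_-$.

By (2.1) and (5.2), when $h\le H$,
$$|\rho-1|+|\rho'|+|b-\beta|\le C/m\quad\text{on }I .$$
Together with (5.3), this shows that for $m\ge m_0$ every element of $\mathcal R$ with $0<h\le H$ and strictly decreasing profile is an $\varepsilon_0$-wave. If $L=1$, then $C$, and hence $m_0$, is universal.

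Assume either that (1.1) holds, or that no $k$-th interface in $\mathcal C$ is tangent to a meridian. We show that $\mathcal C$ ends in corners.

*Step 1: monotonicity persists.* Let $\mathcal M\subset\mathcal C$ be the closed subset where $h\le H$ and $w_s(\gamma(s),s)\le0$ for all $s$. It contains $(\gamma_0,0)$, where both inequalities are strict.

At any other point of $\mathcal M$, the profile is nonincreasing by Lemma 5. It is strictly decreasing because the interface is analytic. Proposition 6(a) gives $h<H$.

We also have $u_y<0$ on $\Gamma$. At $A$ and $B$ this is (5.6). Elsewhere it follows from Proposition 6(b) and (c), or from the absence of meridional tangents. So both inequalities are strict and $\mathcal M$ is open. Hence $\mathcal M=\mathcal C$.

*Step 2: the limits.* By Lemmas 10 and 11, $\overline{\mathcal C}$ is compact and $\overline{\mathcal C}\setminus\mathcal C$ is nonempty. Take any point of this set. It has $\lambda>0$, a nonincreasing profile, and $u=0$ on $\Gamma$, and it violates (5.6).

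If $w(0,s)=0$ for some $s<1$, then $\gamma=0$ on $[s,1]$, so $\nabla u(A)=0$. The same reasoning applies at $B$. In every case, $\nabla u$ vanishes at $A$ or at $B$.

The inequalities of Proposition 6 pass to the limit. There are three cases.

- If $\beta\ge1-\delta$, then $u_y(B)<0$ and $b>0$.
- If $\beta\le\delta$, then $u_y(A)<0$ and $b<1$.
- If $\delta<\beta<1-\delta$, then $0<b<1$.

The quadratic bound required in Lemma 7 follows from (5.5). So that lemma, or its reflection, applies at each stagnant endpoint and yields a right-angle corner there. In particular $0<\gamma<\pi$ on $(0,1)$, so the interface is a Jordan curve. At all its other points $\nabla u\ne0$, so it is analytic there. This proves part 1.

Under (1.1) we have $u_y<0$ on $\Gamma$ away from the corners, and the slopes at the corners are $\pm1$. So the interface is a Lipschitz graph. The first two cases above give exactly $m$ corners. This proves part 2.

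*Step 3: the hemisphere.* Let $L=1$ and $z_1=0$, so that $\beta=\frac12$. The map $T$ and the homotopy in Lemma 9 preserve the closed convex set
$$\{\gamma\in K:\gamma(1-s)=\pi-\gamma(s)\}.$$
Repeating the argument in this set gives a point of $\overline{\mathcal C}\setminus\mathcal C$ that is invariant under (3.2). It has corners at both $A$ and $B$, hence $2m$ corners on the sphere. ∎

### Proof of Theorem 3

We use the following facts from [HMW, Theorem 1.1 and §2]. The curve is continuous, starts at the unit disc, and consists of patches of logarithmic capacity one. For $t>0$ the boundary is an analytic polar graph $r=R(\varphi)$, where $R$ is even, is $2\pi/m$-periodic, and satisfies $R'<0$ on $(0,\pi/m)$. With $-\Delta\psi=\mathbf 1_D$ in $\mathbb R^2$ and $U=\psi+\Omega r^2/2$, the function $U$ is constant on the boundary, and
$$\min_{\partial D(t)}(-\partial_rU)\to0\qquad\text{as }t\to\infty. \tag{6.1}$$

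Dilate each patch to have area $\pi$, and put
$$x=m\varphi,\qquad y=m\log r,\qquad z=-r^2/2,\qquad\rho_m=r^2/m^2 .$$
Then $U=\psi-\Omega z$, and the last two relations in (2.1) hold. The mean stream function satisfies $\bar\psi_z=\frac12$ for $y\le y_B$, and $|\partial_y\bar\psi_z|\le1/m$.

These are the only geometric facts used in the formulas for $w$, in (5.2), and in Lemmas 9 and 11. Those statements therefore hold with $\zeta=0$, $y_k=0$, and $\frac12$ in place of $V(z_k)$. Equation (4.1) holds with $b=2\Omega$.

Consequently, for $m\ge m_0$, each patch on the curve with $0<h\le H$ is an $\varepsilon_0$-wave with $\beta=1$. The height
$$h=m\log\frac{R(0)}{R(\pi/m)}$$
is continuous in $t$ and vanishes at $t=0$. By Proposition 6(a), $h<H$ along the whole curve. Capacity one implies $\min R\le1\le\max R$, so the dilation factors lie in $[e^{-H/m},e^{H/m}]$. By Proposition 6(b),
$$-u_y\ge c\,(y_A-y)\quad\text{on }\Gamma \tag{6.2}$$
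for all $t>0$.

Let $t_j\to\infty$. By Lemma 11, a subsequence of the pairs $(\gamma,\lambda)$ converges, together with $\Omega$, $w$, $w_s$ and the dilation factors. By (6.1), the limiting $w_s$ vanishes somewhere on the limiting arc. Lemma 9 therefore excludes $\lambda=0$.

The limit is a rotating patch satisfying (6.2). So $u_y$ vanishes on $\Gamma$ exactly at $A$. Since $u=0$ on $\Gamma$, the limiting profile is strictly decreasing. Hence the inverse functions, and with them the polar graphs, converge uniformly.

Finally $b=2\Omega>0$, so Lemma 7 gives a right-angle corner at each of the $m$ crests. By Section 4, the boundary is analytic elsewhere. ∎
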